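\documentclass[leqno,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\sw}{\mathfrak{sw}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sE}{\mathscr{E}}
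\newcommand{\sG}{\mathscr{G}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sX}{\mathscr{X}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\delbar}{\bar\partial}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ind}{index}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\Abs}{\lVert}{\rVert}
\DeclarePairedDelimiter{\Inner}{\langle}{\rangle}
\renewcommand{\labelenumi}{\textup{(\arabic{enumi})}}

\title{A Riemann--Roch inequality for $\Z/2\Z$ harmonic spinors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  \noindent
  A closed oriented $4$--manifold with $b^+ - b_1 \geq 2$ and a non-zero Seiberg--Witten invariant is shown to admit a $\Z/2\Z$ harmonic spinor for \emph{every} Riemannian metric.
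  In fact, these spinors and their twists by line bundles come in families which behave like adjoint linear systems.
  Their zero loci carry the expected homology class.
  Their dimension, and the number of points through which a zero locus can be made to pass, obey a Riemann--Roch inequality which is sharp on K\"ahler surfaces.
  In contrast, every closed oriented $3$--manifold has a non-empty open set of metrics and $\SU(2)$--connections without any $\Z/2\Z$ harmonic spinors.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{Sec_Introduction}

Let $X$ be a closed, connected, oriented $4$--manifold with a Riemannian metric $g$.
Let $L$ be a Hermitian line bundle over $X$ with a unitary connection $B$.

\begin{definition}[{cf.~\cite{Tau14}, \cite[Definition 1.1]{DW21}}]
  \label{Def_Spinor}
  A \textbf{$\Z/2\Z$ harmonic spinor} with respect to $(g,B)$ is a triple formed by:
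  \begin{enumerate}
  \item
    a closed subset $Z \subsetneq X$, the \textbf{zero locus},
  \item
    a spin$^c$ structure $\ft$ on $X\setminus Z$, with spinor bundles $S^\pm$, together with an isometry $\Lambda^2 S^+ \cong L|_{X\setminus Z}$, and
  \item
    a nowhere vanishing $\Phi \in \Gamma(X\setminus Z,S^+)$ with $D_B\Phi = 0$,
  \end{enumerate}
  such that $\nabla_B\Phi$ is square integrable and the extension of $\abs{\Phi}$ by zero is H\"older continuous on $X$.
  It is \textbf{ramified} if the data in (2) do not extend over $X$, and \textbf{untwisted} if $(L,B)$ is trivial.
\end{definition}

In the untwisted case $\ft$ is a spin structure on $X\setminus Z$.
If $X$ is spin, then $\ft$ differs from a given spin structure by a Euclidean line bundle $\fl$, and $\Phi$ lies in the kernel of the Dirac operator twisted by $\fl$, whose analysis is the subject of Bera and Walpuski's article \cite{BW25}.

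\begin{definition}
  \label{Def_Square}
  Identify $\End_0(S^+) = \Lambda^+T^*X\otimes\C$ by Clifford multiplication.
  The \textbf{square} of $\Phi$ is the $L$--valued self-dual $2$--form $\Phi^2$ given by $v \mapsto \Phi\otimes(v\wedge\Phi)$ on $X\setminus Z$ and by zero on $Z$.
  The \textbf{space of $\Z/2\Z$ harmonic spinors} is the subset
  \begin{equation*}
    \fZ(g,B) \subset \bP\bigl(L^2\Omega^+(X,L)\bigr)
  \end{equation*}
  of complex lines spanned by such squares.
\end{definition}

The square determines $Z$ and, locally and up to sign, $\Phi$.
The question studied below is when $\fZ(g,B)$ is non-empty, and how large it must be.

\smallskip

$\Z/2\Z$ harmonic spinors obstruct the compactness of many moduli spaces in gauge theory, the simplest being that of the Seiberg--Witten equation with two spinors \cite{HW15,Tau16}.
Before such moduli spaces can be counted, one has to know whether this obstruction can be removed by a choice of parameters.
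In other words: what is the image of the universal moduli space, which motivates \cite{BW25}, in the space of parameters?
For ordinary harmonic spinors the answer is given by the index: a generic metric has no more of them than the index theorem requires \cite{Mai97,ADH09}.
For $\Z/2\Z$ harmonic spinors there is no linear operator to which this could be applied, because $Z$ is one of the unknowns.
The deformation theory \cite{Tak15,Par23} is local in the parameters and assumes that $Z$ is smooth.
In general $Z$ is known to be rectifiable \cite{Zha17}; see \cite{LPZ26} for recent progress on its regularity.

In dimension three, Doan and Walpuski \cite{DW21} and He and Parker \cite{HP24} have found ramified $\Z/2\Z$ harmonic spinors for \emph{some} parameters.
For $\Z/2\Z$ harmonic $1$--forms, which are tied to the fundamental group, He, Wentworth, and Zhang \cite{HWZ24} obtain existence for every metric on certain $3$--manifolds.
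On closed $4$--manifolds the basic examples are the square roots of holomorphic sections of $K_X\otimes L$ on a K\"ahler surface; cf.~\cite{BrW96,Tha26}.
The main result of this article is that the latter are not an accident of complex geometry.

A spin$^c$ structure is \textbf{basic} if its Seiberg--Witten invariant does not vanish; see Section~\ref{Sec_BlownUp}.
If $b^+(X) = 1$, then a component of the positive cone in $H^2(X,\R)$ is to be fixed, and all invariants are computed in the corresponding chamber.

\begin{theorem}[Riemann--Roch inequality]
  \label{Thm_Main}
  Suppose that $b^+(X) \geq 1$.
  Let $\fs$ be a basic spin$^c$ structure and set
  \begin{equation*}
    n \coloneqq \tfrac18\bigl((c_1(\fs)+2c_1(L))^2 - \sigma(X)\bigr).
  \end{equation*}
  Let $m$ be an integer with $0 \leq m \leq n-1$, and suppose that
  \begin{equation*}
    \textup{(a)}\ \ \fs\otimes L \text{ is not basic}
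    \qquad\text{or}\qquad
    \textup{(b)}\ \ 2m+2 \leq b^+(X)-b_1(X).
  \end{equation*}
  For every $(g,B)$ there is a non-empty compact subset $\fd \subset \fZ(g,B)$ with these properties:
  \begin{enumerate}
  \item
    If $Z$ is the zero locus of a member of $\fd$, then $c_1(\fs)+c_1(L)$ restricts to zero in $H^2(X\setminus Z,\Z)$.
  \item
    Any $m$ points of $X$ lie on the zero locus of some member of $\fd$.
  \item
    The covering dimension of $\fd$ is at least $2m$.
  \end{enumerate}
\end{theorem}

If $X$ is a K\"ahler surface and $c_1(\fs) = c_1(K_X)$, then $n = \chi(K_X\otimes L)$.
Thus $\fd$ is a substitute for the linear system $\abs{K_X\otimes L}$ which exists for an arbitrary metric and an arbitrary connection.
If $b^+(X) \geq 2$, then (a) holds for all but finitely many $L$.
If $L$ is trivial, then (b) implies $m \leq n-1$, because the dimension \eqref{Eq_Dimension} is non-negative for a basic $\fs$.
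This gives the following.

\begin{cor}
  \label{Cor_Untwisted}
  Let $\fs$ be a basic spin$^c$ structure, and let $m \geq 0$ satisfy $2m+2 \leq b^+(X)-b_1(X)$.
  For every Riemannian metric and any $m$ points of $X$ there is an untwisted $\Z/2\Z$ harmonic spinor whose zero locus $Z$ contains these points and satisfies $c_1(\fs)|_{X\setminus Z} = 0$.
  In particular, every metric on a symplectic $4$--manifold with $b^+ - b_1 \geq 2$ admits a $\Z/2\Z$ harmonic spinor.
\end{cor}

The index of the Dirac operator plays no role here, and $X$ need not be spin.
On a product of surfaces of genus two and three, a generic metric has no harmonic spinors, but every metric has $\Z/2\Z$ harmonic spinors.
Moreover, whether $\Z/2\Z$ harmonic spinors can be avoided depends on the smooth structure; see Examples~\ref{Ex_Product} and~\ref{Ex_Exotic}.

In dimension three, $\Z/2\Z$ harmonic spinors are conjectured to occur only along walls of codimension one in the space of metrics and $\SU(2)$--connections \cite{DW21}.
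The count of monopoles with two spinors is defined in the complement of these walls.
For a general $3$--manifold it does not seem to have been known that this complement is non-empty.

\begin{theorem}
  \label{Thm_Three}
  Let $Y$ be a closed, connected, oriented $3$--manifold with a spin structure.
  Denote its spinor bundle by $S$ and the trivial $\SU(2)$--bundle of rank two by $E$.
  There is a non-empty $C^1$--open set of pairs of a metric on $Y$ and a connection on $E$, for each of which there is a $c>0$ such that
  \begin{equation*}
    \Abs{\phi}_{H^1} \leq c\Abs{D\phi}_{L^2}
  \end{equation*}
  for every closed $Z\subset Y$, every Euclidean line bundle $\fl$ over $Y\setminus Z$, and every $\phi \in H_0^1\Gamma(Y\setminus Z,S\otimes E\otimes\fl)$.
  For these pairs there is no $\Z/2\Z$ harmonic spinor with values in $S\otimes E$, however irregular its zero locus.
\end{theorem}

By \cite[Theorem 1.5 and Appendix A]{HW15}, for these parameters the moduli spaces of the Seiberg--Witten equation with two spinors on $Y$ are compact, for all spin$^c$ structures at once.

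\smallskip

The article is organised as follows.
Section~\ref{Sec_Limits} recalls Taubes' compactness theorem \cite{Tau16}, which is the one deep analytic input to Theorem~\ref{Thm_Main}.
It turns unbounded sequences of monopoles with two spinors into $\Z/2\Z$ harmonic spinors.
The section also shows how to force a point into the limiting zero locus.
The idea of detecting $\Z/2\Z$ harmonic spinors through the failure of compactness is due to Doan and Walpuski \cite{DW21}.
The relation between the zero locus of a limit and the first Chern class appears in \cite{Hay19} and \cite[Proposition 1.2]{Tau16}.

Section~\ref{Sec_Cobordism} produces the unbounded sequences.
Modulo the rotation of one of the two spinors, the moduli space is a cobordism between its end and the links of the ordinary moduli spaces of $\fs$ and $\fs\otimes L$.
The hypotheses of Theorem~\ref{Thm_Main} provide a cohomology class which detects exactly one of the two links.
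This is an abelian relative of the cobordism of Pidstrigach and Tyurin \cite{PT95} (see also \cite{FL01}), set up using the blow-up of Kronheimer and Mrowka \cite{KM07}.
Dedushenko, Gukov, and Putrov \cite{DGP17} use this symmetry to \emph{define} equivariant multi-monopole invariants by the localisation formula.
The poles of their Laurent polynomials are the formal counterpart of the non-compactness exploited here.
Nguyen and Thakar \cite{NT26} derive a different constraint from compactness, on spin manifolds, using $\mathrm{Pin}(2)$--symmetry.

Section~\ref{Sec_Examples} discusses the size of the zero loci and ramification, and shows that Theorem~\ref{Thm_Main} is sharp on K\"ahler surfaces.

Section~\ref{Sec_Three} proves Theorem~\ref{Thm_Three} by stretching an open book whose pages carry very stable bundles, in a parabolic version of the sense of Laumon \cite{Lau88}.
Its closest precursors are the work of Doan \cite{Doa19} on $S^1\times\Sigma$, where the exceptional parameters on a closed surface are shown to have codimension two, and Wilson's adiabatic limit for multi-monopoles on mapping tori \cite{Wil26}.

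\smallskip

Two things are not proved here.
Nothing is asserted about the smoothness of the zero loci in Theorem~\ref{Thm_Main}.
The open set in Theorem~\ref{Thm_Three} is not shown to be dense, so the codimension one conjecture is not settled.

\paragraph{Conventions.}
Homology and cohomology have real coefficients unless indicated otherwise.
Hermitian products are linear in the first variable, $\Delta = \rd^*\rd$, and $\gamma$ denotes Clifford multiplication.
Fix a smooth $\beta\colon[0,\infty)\to[0,1]$ which equals one on $[0,1/2]$ and has support in $[0,1)$.
The symbol $\lesssim$ suppresses a constant which depends on the background data only.

\section{The Seiberg--Witten equation with two spinors, I: limits}
\label{Sec_Limits}

This section explains how large monopoles give rise to $\Z/2\Z$ harmonic spinors.
Fix $(g,B)$, a spin$^c$ structure $\fs$ with spinor bundles $W^\pm$, a spin$^c$ connection $A_0$, and $\eta\in\Omega^+(X,i\R)$.

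\subsection{The equation}

Set $W_1^\pm \coloneqq W^\pm$ and $W_2^\pm \coloneqq W^\pm\otimes L$.
Every $a\in\Omega^1(X,i\R)$ determines the connections $A_0+a$ on $W_1^\pm$ and $(A_0+a)\otimes B$ on $W_2^\pm$.
Both Dirac operators, and their direct sum, are denoted by $D_a$.
For $\psi\in W_i^+$ set $\mu(\psi) \coloneqq \psi\psi^* - \frac12\abs{\psi}^2 \in \End_0(W^+)$.

\begin{definition}
  For $\Psi = (\psi_1,\psi_2) \in \Gamma(W_1^+\oplus W_2^+)$ set $\mu(\Psi) \coloneqq \mu(\psi_1)+\mu(\psi_2)$.
  The \textbf{Seiberg--Witten equation with two spinors} is
  \begin{equation}
    \label{Eq_SW}
    D_a\Psi = 0 \quad\text{and}\quad \gamma(\rd^+a+\eta) = \mu(\Psi).
  \end{equation}
  With $\Theta \coloneqq \Lambda^2W^+\otimes L$, and $(-)_0$ denoting the trace-free part, set
  \begin{equation*}
    \delta(\Psi) \coloneqq \psi_1\wedge\psi_2 \in \Gamma(\Theta)
    \quad\text{and}\quad
    q(\Psi) \coloneqq (\psi_2\psi_1^*)_0 \in \Gamma(\End_0(W^+)\otimes L) = \Omega^+(X,L).
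  \end{equation*}
\end{definition}

Observe that $c_1(\Theta) = c_1(\fs)+c_1(L)$ and that $q(\Psi)$ is gauge invariant.
In local unitary frames $\Psi$ is a $2\times2$ matrix with $\det\Psi = \delta(\Psi)$ and $\Psi\Psi^* = \frac12\abs{\Psi}^2+\mu(\Psi)$.
Hence, with $\abs{\mu}^2 = \tr\mu^2$,
\begin{equation}
  \label{Eq_Determinant}
  \abs{\delta(\Psi)}^2 = \tfrac14\abs{\Psi}^4 - \tfrac12\abs{\mu(\Psi)}^2.
\end{equation}
By the Weitzenb\"ock formula, every solution of \eqref{Eq_SW} satisfies
\begin{equation}
  \label{Eq_Weitzenbock}
  \tfrac12\Delta\abs{\Psi}^2 + \abs{\nabla_a\Psi}^2 + \abs{\mu(\Psi)}^2 = \Inner{\mathscr{R}\Psi,\Psi},
\end{equation}
where the endomorphism $\mathscr{R}$ depends only on $g$, $A_0$, $B$, and $\eta$.

\begin{theorem}[{Taubes \cite[Theorem 1.1]{Tau16}}]
  \label{Thm_Taubes}
  Let $(a_k,r_k\Psi_k)$ be a sequence of solutions of \eqref{Eq_SW} with $\Abs{\Psi_k}_{L^2} = 1$ and $r_k\to\infty$.
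  After passing to a subsequence, there are a closed subset $Z\subsetneq X$ and a smooth pair $(a,\Psi)$ over $X\setminus Z$, with $\Psi$ nowhere vanishing, such that:
  \begin{enumerate}
  \item
    $D_a\Psi = 0$, $\mu(\Psi) = 0$, and $\nabla_a\Psi$ is square integrable.
  \item
    The extension of $\abs{\Psi}$ by zero is H\"older continuous, and $\abs{\Psi_k}$ converges to it uniformly on $X$.
  \item
    After gauge transformations over $X\setminus Z$, on compact subsets of $X\setminus Z$, $a_k$ converges to $a$ weakly in $H^1$ and $\Psi_k$ converges to $\Psi$ weakly in $H^2$.
  \end{enumerate}
\end{theorem}

This is the cited theorem for the Clifford module $W_1\oplus W_2$ and the trivial line bundle, with $Z$ taken to be the entire zero set of the limit of $\abs{\Psi_k}$.
This limit has $L^2$ norm one; therefore, $Z\neq X$.

\subsection{The Haydys correspondence}

The next proposition is essentially contained in \cite[Appendix A]{HW15} and \cite[Proposition 1.2]{Tau16}.
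A proof is included because the precise form of the correspondence is needed.

\begin{prop}
  \label{Prop_Limit}
  In the situation of Theorem~\ref{Thm_Taubes}, $\Theta$ is trivial over $X\setminus Z$; $\Phi\coloneqq\psi_2$ is a $\Z/2\Z$ harmonic spinor with zero locus $Z$; and $q(\Psi_k)$ converges to $\Phi^2$ in $L^2\Omega^+(X,L)$.
\end{prop}

\begin{proof}
  Since $\mu(\Psi) = 0$, the matrix $\Psi$ is a multiple of a unitary matrix.
  Therefore, $\abs{\psi_1}^2 = \abs{\psi_2}^2 = \abs{\delta(\Psi)} = \frac12\abs{\Psi}^2$, and $\vartheta \coloneqq \delta(\Psi)/\abs{\delta(\Psi)}$ trivialises $\Theta$ over $X\setminus Z$.

  To see that $\vartheta$ is parallel, work over a ball in $X\setminus Z$.
  The spinor bundles $S_0^\pm$ of its spin structure have a parallel quaternionic structure $j$ which commutes with $\gamma$.
  Trivialise $\Lambda^2S_0^+$ by $v\wedge w \mapsto \Inner{v,jw}$.
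  Write $W^\pm = S_0^\pm\otimes N$.
  Choose unitary trivialisations of $L$ and $N$ with respect to which $\vartheta = 1$.
  Then $\Inner{\psi_1,j\psi_2} = \abs{\psi_1}\abs{\psi_2}$; that is: $\psi_1 = j\psi_2$.
  The connection on $W_i^\pm$ differs from the spin connection by an imaginary $1$--form $\alpha_i$, and $\nabla\vartheta = (\alpha_1+\alpha_2)\otimes\vartheta$.
  Since $j$ is anti-linear, the two Dirac equations read
  \begin{equation*}
    j\bigl(D\psi_2 - \gamma(\alpha_1)\psi_2\bigr) = 0
    \quad\text{and}\quad
    D\psi_2 + \gamma(\alpha_2)\psi_2 = 0.
  \end{equation*}
  Hence $\gamma(\alpha_1+\alpha_2)\psi_2 = 0$, which forces $\alpha_1+\alpha_2 = 0$.

  Let $\ft$ be the restriction of $\fs\otimes L$ to $X\setminus Z$.
  The isometry $\Lambda^2W_2^+ = \Theta\otimes L \cong L$ given by $\vartheta$ carries the induced connection to $B$.
  Consequently, $D_B\Phi = 0$.
  The remaining conditions in Definition~\ref{Def_Spinor} follow from Theorem~\ref{Thm_Taubes}.

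  In the above trivialisations $\psi_2\psi_1^*(v) = \psi_2\Inner{v,j\psi_2} = \Phi^2(v)$; therefore, $q(\Psi) = \Phi^2$.
  By Theorem~\ref{Thm_Taubes}, $q(\Psi_k)$ converges to $q(\Psi)$ in $L^2$ on compact subsets of $X\setminus Z$.
  Moreover, for every $\epsilon>0$ and $k\gg1$, $\abs{q(\Psi_k)} \lesssim \abs{\Psi_k}^2 \leq 2\epsilon$ on $\{\abs{\Psi}^2<\epsilon\}$.
  This proves the last assertion.
\end{proof}

\subsection{Point conditions}

The convergence in Theorem~\ref{Thm_Taubes}~(3) just fails to imply pointwise convergence.
Nevertheless, the following is true.

\begin{prop}
  \label{Prop_Point}
  In the situation of Theorem~\ref{Thm_Taubes}, if $x\in X$ and $\delta(\Psi_k)(x) = 0$ for every $k$, then $x\in Z$.
\end{prop}

\begin{proof}
  By \eqref{Eq_Determinant}, it suffices to show that $\mu(\Psi_k)(x)\to0$ for every $x\notin Z$.
  Set $\epsilon_k \coloneqq 1/r_k$.
  Applying \eqref{Eq_Weitzenbock} to $r_k\Psi_k$ gives
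  \begin{equation*}
    \tfrac12\Delta\bigl(\abs{\Psi_k}^2 - \abs{\Psi_k}^2(x)\bigr) + \epsilon_k^{-2}\abs{\mu(\Psi_k)}^2 \lesssim 1.
  \end{equation*}
  Multiply by $\beta(d(x,-)/2\epsilon_k)$ and integrate by parts to obtain
  \begin{equation}
    \label{Eq_MuSmall}
    \epsilon_k^{-4}\int_{B_{\epsilon_k}(x)}\abs{\mu(\Psi_k)}^2
    \lesssim
    \sup_{B_{2\epsilon_k}(x)} \abs[\big]{\abs{\Psi_k}^2 - \abs{\Psi_k}^2(x)} + \epsilon_k^2.
  \end{equation}
  The right-hand side tends to zero because $\abs{\Psi_k}$ converges uniformly to a continuous function.

  Rescale $B_{\epsilon_k}(x)$ to the unit ball.
  The rescaled metrics and background connections converge smoothly to flat ones.
  The $L^2$ norm of $\rd a_k$ is scale invariant, and it is bounded by Theorem~\ref{Thm_Taubes}~(3) because $x\notin Z$.
  By \eqref{Eq_SW}, $\abs{\rd^+a_k} \lesssim \epsilon_k^{-2}$; hence, after rescaling, $\rd^+a_k$ is bounded in $L^\infty$.
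  In Coulomb gauge on the unit ball, with Neumann boundary condition, $a_k$ is bounded in $H^1$.
  The interior estimate for $\rd^+\oplus\rd^*$ bounds $a_k$ in $W^{1,8}\subset L^\infty$ on the ball of radius $3/4$.
  Since $\Psi_k$ is uniformly bounded and $D_{a_k}\Psi_k = 0$, it is bounded in $W^{1,8}\subset C^{0,1/2}$ on the ball of radius $1/2$.
  Therefore, the rescaled functions $\abs{\mu(\Psi_k)}$ are equicontinuous on this ball.
  By \eqref{Eq_MuSmall} they tend to zero in $L^2$, and thus also at its centre.
\end{proof}

\section{The Seiberg--Witten equation with two spinors, II: the cobordism}
\label{Sec_Cobordism}

This section proves Theorem~\ref{Thm_Main}, whose hypotheses are in force from Section~\ref{Sec_BlownUp} on.

\subsection{Euler classes}

A \textbf{Fredholm problem} is a smooth section $\xi$ of a Hilbert bundle $\sE$ over a Hilbert manifold $\sX$, possibly with boundary, subject to the following: $\xi^{-1}(0)$ is compact, the derivative of $\xi$ along $\xi^{-1}(0)$ is Fredholm of constant index, and its determinant line bundle is oriented.
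If $\partial\sX = \emptyset$, then integration over the zero set of a small transverse perturbation of $\xi$ defines a linear map
\begin{equation*}
  \textstyle\int_\xi \colon H^*(\sX)\to\R.
\end{equation*}

\begin{theorem}[{\cite{Bru96,CMS03}}]
  \label{Thm_Euler}
  This map is well-defined and has these properties:
  \begin{enumerate}
  \item
    If $c$ restricts to zero on a neighbourhood of $\xi^{-1}(0)$, then $\int_\xi c = 0$.
  \item
    If $\sE = \sE'\oplus\sE''$, $\xi = (\xi',\xi'')$, and $\xi'$ is transverse to the zero section with zero set $\sX'$, then $\int_\xi c = \int_{\xi''|_{\sX'}}c|_{\sX'}$ with respect to the induced orientation.
  \item
    If $\sX$ is a closed oriented finite-dimensional manifold and $\sE$ is oriented and of finite rank, then $\int_\xi c = \Inner{c\cup e(\sE),[\sX]}$.
  \item
    If $\sX$ has a boundary, then $\int_{\xi|_{\partial\sX}}c|_{\partial\sX} = 0$ for every $c\in H^*(\sX)$.
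  \end{enumerate}
\end{theorem}

Only one computation is required.
It is familiar from the wall-crossing formula for the Seiberg--Witten invariant.

\begin{lemma}
  \label{Lem_Segre}
  Let $M$ be a closed oriented manifold.
  Let $P\colon\sH\to\sK$ be a smooth family of complex Fredholm operators of index $p$ between infinite-dimensional Hilbert bundles over $M$.
  Regard $P$ as a section $\xi$ of $\Hom(\sO(-1),\sK)$ over $\bP(\sH)$, with the complex orientation along the fibres.
  Set $h\coloneqq c_1(\sO(1))$.
  For every $\alpha\in H^*(M)$ and $j\geq0$
  \begin{equation*}
    \textstyle\int_\xi \alpha\, h^j = \Inner{\alpha\cup c_{j-p+1}(-\ind P),[M]}.
  \end{equation*}
\end{lemma}

\begin{proof}
  Choose a subbundle $V\subset\sK$ of finite rank $v$ with $V+\im P = \sK$.
  Then $U\coloneqq P^{-1}(V)$ is a vector bundle of rank $p+v$ and $\ind P = U-V$.
  The component of $\xi$ in a complement of $V$ vanishes transversely along $\bP(U)$.
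  By Theorem~\ref{Thm_Euler}~(2) and (3),
  \begin{equation*}
    {\textstyle\int_\xi} \alpha\,h^j = \sum_{i=0}^v \Inner{\alpha\,c_i(V)\,h^{j+v-i},[\bP(U)]}.
  \end{equation*}
  Integration along the fibres of $\bP(U)$ maps $h^{p+v-1+\ell}$ to $c_\ell(-U)$.
  The assertion follows from the Whitney sum formula.
\end{proof}

\subsection{The blown-up moduli space}
\label{Sec_BlownUp}

Set $\fs_1\coloneqq\fs$ and $\fs_2\coloneqq\fs\otimes L$.
Choose $x_0\in X$.
Set
\begin{equation*}
  \sA \coloneqq H^3\Omega^1(X,i\R), \quad
  \sG_0 \coloneqq \{u\in H^4(X,\mathrm{U}(1)) : u(x_0) = 1\}, \quad\text{and}\quad
  \sB \coloneqq \sA/\sG_0,
\end{equation*}
where $H^3$ and $H^4$ refer to Sobolev spaces.
The Dirac operators define families of Fredholm operators between the Hilbert bundles
\begin{equation*}
  \sH_i \coloneqq \sA\times_{\sG_0}H^3\Gamma(W_i^+)
  \quad\text{and}\quad
  \sK_i \coloneqq \sA\times_{\sG_0}H^2\Gamma(W_i^-)
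\end{equation*}
over $\sB$.
Denote their complex indices by $n_i$.
By the index theorem, $n_2 = n$.
Set
\begin{equation*}
  \sP_i \coloneqq \bP(\sH_i), \quad
  h_i \coloneqq c_1(\sO_{\sP_i}(1)), \quad\text{and}\quad
  \sP \coloneqq \sP_1\times_\sB\sP_2.
\end{equation*}
Pullbacks are suppressed from the notation.
By the Leray--Hirsch theorem, $H^*(\sP_i) = H^*(\sB)[h_i]$.

The map $(a,\psi)\mapsto(a,[\psi],\Abs{\psi}_{L^2}^2)$ identifies the space of irreducible configurations for $\fs_i$, modulo all gauge transformations, with $\sP_i\times(0,\infty)$.
Denote by $\fM_i$ the moduli space of the ordinary Seiberg--Witten equation
\begin{equation*}
  D_a\psi = 0 \quad\text{and}\quad \gamma(\rd^+a+\eta) = \mu(\psi)
  \quad\text{for}\quad \psi\in\Gamma(W_i^+).
\end{equation*}
The following facts are standard \cite{Mor96,KM07}.
If the harmonic part of $\eta$ is non-zero, then there are no solutions with $\psi = 0$.
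For $\eta$ in a residual set, $\fM_i\subset\sP_i\times(0,\infty)$ is cut out transversely and is a closed manifold of dimension
\begin{equation}
  \label{Eq_Dimension}
  d_i = 2n_i - 1 + b_1(X) - b^+(X).
\end{equation}
An orientation of $H^1(X)\oplus H^+(X)$ orients $\fM_i$.
The class $[\fM_i]\in H_{d_i}(\sP_i)$ is the \textbf{Seiberg--Witten invariant} of $\fs_i$.
It is independent of $g$, $A_0$, $B$, and $\eta$, provided that for $b^+(X) = 1$ the harmonic part of $i\eta$ lies in the chosen component of the positive cone.
If $b^+(X)\geq2$, then only finitely many spin$^c$ structures are basic.
If, in addition, $X$ is symplectic, then its canonical spin$^c$ structure and the conjugate thereof are basic \cite{Wit94,Tau94}.

\emph{Fix} an $\eta$ which is as above for both $\fs_1$ and $\fs_2$.

\begin{definition}
  Define a section $\sw$ of
  \begin{equation*}
    \Hom(\sO_{\sP_1}(-1),\sK_1)\oplus\Hom(\sO_{\sP_2}(-1),\sK_2)\oplus H^2\Gamma(i\mathfrak{su}(W^+))
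  \end{equation*}
  over $\sP\times[0,\infty)^2$ as follows.
  For $\Abs{\phi_1}_{L^2} = \Abs{\phi_2}_{L^2} = 1$ set
  \begin{equation*}
    \sw(a,[\phi_1],[\phi_2],t_1,t_2)
    \coloneqq
    \bigl(D_a|_{\C\phi_1},\, D_a|_{\C\phi_2},\, \gamma(\rd^+a+\eta) - t_1\mu(\phi_1) - t_2\mu(\phi_2)\bigr).
  \end{equation*}
  The \textbf{blown-up moduli space} is $\fN\coloneqq\sw^{-1}(0)$.
  Its \textbf{level sets} are $\fN_T \coloneqq \fN\cap\{t_1+t_2 = T\}$.
\end{definition}

Every point of $\fN_T$ yields a solution $(a,\Psi)$ of \eqref{Eq_SW} with
\begin{equation*}
  \Psi = (\sqrt{t_1}\phi_1,\sqrt{t_2}\phi_2) \quad\text{and}\quad \Abs{\Psi}_{L^2}^2 = T.
\end{equation*}
It is unique up to gauge transformations and constant rotations of $\psi_2$.

\begin{prop}
  \label{Prop_Fredholm}
  Denote by $\Delta_T$ the triangle $\{t_1,t_2\geq0,\ t_1+t_2\leq T\}$ with its vertices removed.
  There is a $T_0>0$ such that for every $T\geq T_0$ the restriction of $\sw$ to $\sP\times\Delta_T$ is a Fredholm problem.
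\end{prop}

\begin{proof}
  Consider a point of $\fN$ with $t_1+t_2\leq T$.
  Choose a gauge in which $\rd^*a = 0$ and the harmonic part of $a$ lies in a fixed compact set.
  By elliptic regularity, $a$, $\phi_1$, and $\phi_2$ are smooth.
  By \eqref{Eq_Weitzenbock}, $\Delta\abs{\Psi}^2\lesssim\abs{\Psi}^2$; hence, the mean value inequality gives $\Abs{\Psi}_{L^\infty}^2\lesssim T$.
  This bounds $\rd^+a$ in $L^\infty$, and thus $a$ in $W^{1,p}$ for every $p<\infty$.
  Since $D_a\phi_i = 0$ and $\Abs{\phi_i}_{L^2} = 1$, $\phi_i$ is bounded in $W^{2,p}$.
  Bootstrapping bounds all derivatives of $a$, $\phi_1$, and $\phi_2$ in terms of $T$.
  Therefore, $\fN\cap\{t_1+t_2\leq T\}$ is compact.

  $\fN$ has no point with $t_1 = t_2 = 0$, because the harmonic part of $\eta$ is non-zero.
  A point of $\fN$ with $t_2 = 0$ lies over $\fM_1$, and one with $t_1 = 0$ lies over $\fM_2$.
  As $\fM_1$ and $\fM_2$ are compact, $\fN$ also avoids the vertices $(T,0)$ and $(0,T)$ if $T$ is large.

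  At a point of $\fN$ the tangent space is
  \begin{equation*}
    \ker\rd^* \oplus \Hom(\C\phi_1,\sH_1/\C\phi_1) \oplus \Hom(\C\phi_2,\sH_2/\C\phi_2) \oplus \R^2,
  \end{equation*}
  and the derivative of $\sw$ is the sum of $\gamma\rd^+\oplus D_a\oplus D_a\oplus0$ and a compact operator.
  In particular, it is Fredholm.
  Scale the compact operator to zero.
  Since the two middle summands are complex linear, the orientation of $H^1(X)\oplus H^+(X)$ orients the determinant line bundle.
\end{proof}

The homotopy at the end of this proof is the one which is also used to orient $\fM_1$ and $\fM_2$.

\subsection{The cohomology of the level sets}

The next statement is the heart of the matter.

\begin{prop}
  \label{Prop_Level}
  Let $T\geq T_0$.
  Neither $(h_2+h_1)^m$ nor $(h_2-h_1)^m$ restricts to zero on any neighbourhood of $\fN_T$ in $\sP\times[0,\infty)^2$.
  In particular, $\fN_T\neq\emptyset$.
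\end{prop}

\begin{proof}
  Since $\fs_1$ is basic, there is an $\alpha\in H^{d_1}(\sP_1)$ with $\Inner{\alpha,[\fM_1]}\neq0$.
  Set
  \begin{equation*}
    c \coloneqq \alpha\,(h_2\pm h_1)^m\,h_2^{\,n-1-m} \in H^{d_1+2n-2}(\sP).
  \end{equation*}
  The boundary of $\sP\times\Delta_T$ consists of the faces $\{t_2 = 0\}$, $\{t_1 = 0\}$, and $\{t_1+t_2 = T\}$.
  Denote the restrictions of $\sw$ to these by $\xi_1$, $\xi_2$, and $\xi_T$ respectively.
  By Theorem~\ref{Thm_Euler}~(4),
  \begin{equation}
    \label{Eq_Stokes}
    \textstyle\int_{\xi_1}c + \int_{\xi_2}c + \int_{\xi_T}c = 0.
  \end{equation}

  The first and third components of $\xi_1$ are the pullback of the Seiberg--Witten equation for $\fs_1$.
  They vanish transversely along $\bP(\sH_2|_{\fM_1})$.
  By Theorem~\ref{Thm_Euler}~(2), up to an overall sign, $\int_{\xi_1}$ is computed by Lemma~\ref{Lem_Segre} applied to $D\colon\sH_2\to\sK_2$ over $\fM_1$.
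  This family has index $n$.
  The class $\alpha h_1$ vanishes on $\fM_1$ because its degree exceeds $d_1$.
  Therefore,
  \begin{equation*}
    \textstyle\int_{\xi_1}c = \int_{\xi_1}\alpha\,h_2^{\,n-1} = \pm\Inner{\alpha,[\fM_1]} \neq 0.
  \end{equation*}

  Likewise, $\int_{\xi_2}$ is computed by Lemma~\ref{Lem_Segre} applied to $D\colon\sH_1\to\sK_1$ over $\fM_2$.
  The class $c$ is a polynomial in $h_1$ whose coefficients lie in $h_2^{\,n-1-m}H^*(\sP_2)$.
  The Chern classes of the index of this family are pulled back from $\sB$.
  Consequently,
  \begin{equation*}
    \textstyle\int_{\xi_2}c = \Inner{h_2^{\,n-1-m}\,\alpha',[\fM_2]}
    \quad\text{for some}\quad \alpha'\in H^*(\sP_2).
  \end{equation*}
  If (a) holds, then $[\fM_2] = 0$.
  If (b) holds, then $2(n-1-m)>d_2$ by \eqref{Eq_Dimension}.
  In either case $\int_{\xi_2}c = 0$.

  By \eqref{Eq_Stokes}, $\int_{\xi_T}c\neq0$.
  Since $\xi_T^{-1}(0) = \fN_T$, the assertion follows from Theorem~\ref{Thm_Euler}~(1).
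\end{proof}

\subsection{Construction of the linear system}

On the open subset of $\sP\times[0,\infty)^2$ on which $q(\phi_1,\phi_2)\neq0$ consider the continuous map
\begin{equation*}
  \kappa(a,[\phi_1],[\phi_2],t_1,t_2) \coloneqq [q(\phi_1,\phi_2)] \in \bP\bigl(L^2\Omega^+(X,L)\bigr).
\end{equation*}
Denote the hyperplane class of the target by $h$.
Since $q$ is anti-linear in $\phi_1$ and linear in $\phi_2$,
\begin{equation}
  \label{Eq_Kappa}
  \kappa^*h = h_2-h_1.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{Thm_Main}]
  Call a sequence $\nu_k\in\fN_{T_k}$ \textbf{escaping} if $T_k\to\infty$.
  By Proposition~\ref{Prop_Level}, such sequences exist.
  By Theorem~\ref{Thm_Taubes} and Proposition~\ref{Prop_Limit}, every escaping sequence has a subsequence along which $\kappa(\nu_k)$ is defined and converges to $[\Phi^2]$, where $\Phi$ is a $\Z/2\Z$ harmonic spinor and $\Theta$ is trivial off its zero locus.

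  Define $\fd$ to be the set of all limits of $\kappa$ along escaping sequences.
  By the above, $\fd$ is a non-empty subset of $\fZ(g,B)$ and satisfies (1).
  Given a sequence $y_k\in\fd$, choose $\nu_k\in\fN_{T_k}$ with $T_k\geq k$ and $\kappa(\nu_k)$ within distance $1/k$ of $y_k$.
  A subsequence of $\kappa(\nu_k)$, and hence of $y_k$, converges in $\fd$.
  Therefore, $\fd$ is compact.

  For $x\in X$ the expression $\phi_1(x)\wedge\phi_2(x)$ defines a continuous section $\delta_x$ of the line bundle
  \begin{equation*}
    \sO_{\sP_1}(1)\otimes\sO_{\sP_2}(1)\otimes(\sA\times_{\sG_0}\Theta_x)
  \end{equation*}
  over $\sP$.
  The last factor is trivial for $x = x_0$, and thus, $X$ being connected, for every $x$.
  Hence this line bundle has first Chern class $h_2+h_1$.
  Let $x_1,\ldots,x_m\in X$.
  On the open set on which $(\delta_{x_1},\ldots,\delta_{x_m})\neq0$ the Euler class $(h_2+h_1)^m$ vanishes.
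  By Proposition~\ref{Prop_Level}, this set does not contain $\fN_T$ for any $T\geq T_0$.
  Therefore, there is an escaping sequence along which all $\delta_{x_j}$ vanish.
  By Proposition~\ref{Prop_Point}, the zero locus of a subsequential limit contains $x_1,\ldots,x_m$.
  This proves (2).

  Suppose that $\dim\fd<2m$.
  Then the \v{C}ech cohomology of $\fd$ vanishes in degree $2m$.
  It is the direct limit of the cohomology of the open neighbourhoods of $\fd$; hence, $h^m$ restricts to zero on one of these, say $U$.
  For $T\gg1$, $\fN_T\subset\kappa^{-1}(U)$: otherwise, there would be an escaping sequence outside of $\kappa^{-1}(U)$, contradicting the first paragraph and the definition of $\fd$.
  By \eqref{Eq_Kappa}, $(h_2-h_1)^m$ vanishes on $\kappa^{-1}(U)$.
  This contradicts Proposition~\ref{Prop_Level} and proves (3).
\end{proof}

\section{Zero loci and examples}
\label{Sec_Examples}

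This section examines the spinors provided by Theorem~\ref{Thm_Main}.
The following observation, a variant of \cite[Lemma 2.4]{Tau14}, justifies integration by parts.
It holds in every dimension and for every Dirac bundle.

\begin{lemma}
  \label{Lem_CutOff}
  If $\Phi$ is a $\Z/2\Z$ harmonic spinor, then $\Phi_\epsilon\coloneqq(1-\beta(\abs{\Phi}/\epsilon))\Phi$ is smooth, has compact support in $X\setminus Z$, and converges to $\Phi$ in $H^1$ as $\epsilon\downarrow0$.
\end{lemma}

\begin{proof}
  The support of $\Phi_\epsilon$ is contained in $\{\abs{\Phi}\geq\epsilon/2\}$.
  By Kato's inequality, $\abs{\nabla(\Phi-\Phi_\epsilon)}\lesssim\abs{\nabla\Phi}$; moreover, $\Phi-\Phi_\epsilon$ is supported in $\{0<\abs{\Phi}<\epsilon\}$.
  Apply the dominated convergence theorem.
\end{proof}

\subsection{The size of the zero locus}

\begin{prop}
  \label{Prop_Size}
  If $c_1(\fs)+c_1(L)\neq0$ in $H^2(X,\Z)$, then the zero locus $Z$ of every member of $\fd$ is $2$--rectifiable and satisfies $0<\mathcal{H}^2(Z)<\infty$.
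\end{prop}

\begin{proof}
  Locally, $\pm\Phi$ is a two-valued harmonic section of a Dirac bundle, with finite energy and H\"older continuous norm.
  Zhang \cite{Zha17} has proved that the zero set of such a section on a connected $4$--manifold is either everything, or $2$--rectifiable with locally finite $2$--dimensional Minkowski content.
  Since $X$ is connected and $Z\neq X$, only the lower bound remains to be proved.

  Suppose that $\mathcal{H}^2(Z) = 0$.
  Let $X^{(2)}$ be the $2$--skeleton of a smooth triangulation.
  Choose diffeomorphisms $f_v$, depending smoothly on $v$ in a ball $V\subset\R^N$, such that $f_0 = \mathrm{id}$ and $v\mapsto f_v(x)$ is a submersion for every $x$.
  For every $2$--simplex $\Sigma$ the set $\{(x,v)\in\Sigma\times V : f_v(x)\in Z\}$ is locally diffeomorphic to a subset of $Z\times\R^{N-2}$.
  Hence it is $\mathcal{H}^N$--null, and so is its projection to $V$.
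  Therefore, $f_v(X^{(2)})\cap Z = \emptyset$ for some $v$.
  Since $H^2(X,\Z)\to H^2(X^{(2)},\Z)$ is injective, this contradicts Theorem~\ref{Thm_Main}~(1).
\end{proof}

\subsection{Ramification}

If $c_1(L)$ does not reduce to $w_2(X)$, then $L$ is not the determinant of a spin$^c$ structure on $X$; hence, every $\Z/2\Z$ harmonic spinor is ramified.
In particular, this applies to Corollary~\ref{Cor_Untwisted} unless $X$ is spin.
In the spin case the point conditions can be used instead.

\begin{prop}
  \label{Prop_Ramified}
  Suppose that $X$ is spin and has a basic spin$^c$ structure.
  Set $m\coloneqq\max\{0,-\sigma(X)/16\}$.
  If $2m+2\leq b^+(X)-b_1(X)$, then an open and dense set of metrics admits ramified untwisted $\Z/2\Z$ harmonic spinors.
\end{prop}

\begin{proof}
  For an open and dense set of metrics, and each of the finitely many spin structures, the space of positive harmonic spinors has the least dimension permitted by the index theorem \cite{Mai97,ADH09}; that is: it has quaternionic dimension $m$.
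  Evaluation at a point is quaternionic linear, and a non-zero harmonic spinor does not vanish on an open set.
  Therefore, for $(x_1,\ldots,x_m)$ in an open and dense subset of $X^m$, no non-zero positive harmonic spinor vanishes at all $x_j$.

  Let $\Phi$ be given by Corollary~\ref{Cor_Untwisted} for such points.
  If $\Phi$ were not ramified, then, by Lemma~\ref{Lem_CutOff}, its extension by zero would be a weak solution of the Dirac equation for some spin structure on $X$.
  It would be a non-zero harmonic spinor vanishing at all $x_j$.
\end{proof}

\begin{example}
  \label{Ex_Product}
  Let $X$ be a product of surfaces of genus $g_1,g_2\geq2$, not both equal to two.
  It is spin and K\"ahler, $\sigma(X) = 0$, and $b^+-b_1 = 2(g_1-1)(g_2-1)-1\geq3$.
  For a generic metric the Dirac operator of every spin structure is invertible.
  Nevertheless, $\fZ$ is non-empty, has dimension at least $2(g_1-1)(g_2-1)-4$, and consists of ramified spinors.
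\end{example}

\begin{example}
  \label{Ex_Exotic}
  By Corollary~\ref{Cor_Untwisted}, every metric on $K3\#\overline{\C P}{}^2$ admits a ramified untwisted $\Z/2\Z$ harmonic spinor whose zero locus carries the exceptional class.
  By Freedman's theorem, this manifold is homeomorphic to $3\C P^2\#20\overline{\C P}{}^2$.
  The latter has a metric of positive scalar curvature.
  By the Weitzenb\"ock formula and Lemma~\ref{Lem_CutOff}, this metric admits no untwisted $\Z/2\Z$ harmonic spinor.
\end{example}

\subsection{K\"ahler surfaces}

The following is well known in essence; cf.~\cite{BrW96,Tha26}.

\begin{prop}
  \label{Prop_Kahler}
  Suppose that $(X,g)$ is K\"ahler and $F_B^{0,2} = 0$.
  The zero locus of every $\Z/2\Z$ harmonic spinor is contained in the zero set of a non-zero holomorphic section of $K_X\otimes L$ or of $K_X\otimes L^{-1}$.
  If $H^0(K_X\otimes L^{-1}) = 0$, then $\fZ(g,B)\subset\bP H^0(K_X\otimes L)$.
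\end{prop}

\begin{proof}
  Over $X\setminus Z$, $S^+ = N\oplus(\Lambda^{0,2}T^*X\otimes N)$ for a holomorphic square root $N$ of $K_X\otimes L$, and $D_B = \sqrt2(\delbar+\delbar^*)$.
  Write $\Phi = (u,v)$ and $\Phi_\epsilon = (u_\epsilon,v_\epsilon)$.
  Since $\delbar^2 = 0$, by Lemma~\ref{Lem_CutOff},
  \begin{equation*}
    2\Abs{\delbar u_\epsilon}_{L^2}^2 + 2\Abs{\delbar^*v_\epsilon}_{L^2}^2 = \Abs{D_B\Phi_\epsilon}_{L^2}^2 \to 0.
  \end{equation*}
  The squares $u_\epsilon^2$ and $\bar v_\epsilon^2$ are smooth sections of $K_X\otimes L$ and $K_X\otimes L^{-1}$ over $X$, and $\delbar$ of each tends to zero in $L^1$.
  Hence $u^2$ and $\bar v^2$, extended by zero, are holomorphic.
  They do not both vanish identically.
  If $v = 0$, then $\Phi^2$ is a constant multiple of $u^2$.
\end{proof}

\begin{example}[sharpness in case (a)]
  Let $X$ be a projective surface with $p_g>0$, $c_1(\fs) = c_1(K_X)$, and $L$ a high power of an ample line bundle.
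  Theorem~\ref{Thm_Main} applies with $m = n-1$.
  Moreover, $h^0(K_X\otimes L) = n$ and $h^0(K_X\otimes L^{-1}) = 0$.
  For a K\"ahler metric and a Chern connection, $\dim\fZ(g,B)\leq2(n-1)$ and no zero locus contains $n$ general points.
\end{example}

\begin{example}[sharpness in case (b)]
  Let $X$ be a K\"ahler surface with $b_1 = 0$ and let $L$ be trivial.
  If $p_g>0$, then Corollary~\ref{Cor_Untwisted} applies with $m = p_g-1$.
  For a K\"ahler metric no zero locus contains $p_g$ general points.
  If $p_g = 0$, that is: $b^+-b_1 = 1$, then a K\"ahler metric has no $\Z/2\Z$ harmonic spinor.
  Consequently, every metric on $X$ admits an untwisted $\Z/2\Z$ harmonic spinor if and only if $p_g>0$.
\end{example}

\section{Non-existence in dimension three}
\label{Sec_Three}

This section proves Theorem~\ref{Thm_Three}.
From now on $B$ denotes an $\SU(2)$--connection on $E$.
A \textbf{test section} of a vector bundle $V$ is a smooth compactly supported section of $V\otimes\fl$ over an open subset $U$, where both $U$ and the Euclidean line bundle $\fl\to U$ are arbitrary.
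A \textbf{test spinor} is a test section of $S\otimes E$.
Test sections restrict to closed submanifolds, and the Weitzenb\"ock formula can be integrated for test spinors as usual.
All constants below are independent of $U$ and $\fl$.

\begin{lemma}
  \label{Lem_Circle}
  Let $V$ be a Hermitian vector bundle over $\R/2\pi\Z$ with a unitary connection whose holonomy squares to $-1$.
  Every test section satisfies $\Abs{\phi}_{L^2}\leq4\Abs{\nabla\phi}_{L^2}$.
\end{lemma}

\begin{proof}
  If $U$ is the whole circle, then the holonomy of $V\otimes\fl$ also squares to $-1$, and the spectrum of $i\nabla$ lies in $\frac14+\frac12\Z$.
  Otherwise, $U$ is a union of arcs of length at most $2\pi$, whose first Dirichlet eigenvalues are at least $\frac14$.
\end{proof}

\subsection{Open books}

By Alexander's theorem \cite{Ale23}, $Y$ has an open book decomposition.
This amounts to the following data: a closed connected oriented surface $\Sigma$; a non-empty finite set $P\subset\Sigma$, whose points are the centres of disjoint coordinate discs $\{\abs{w}\leq1\}$; and an orientation-preserving diffeomorphism $f$ of $\Sigma$ which is the identity near these discs.
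Denote the mapping torus of $f$ by $M\to\R/\Z$, and the coordinate on the base by $\tau$.
Set
\begin{equation*}
  \mathring\Sigma\coloneqq\Sigma\setminus P
  \quad\text{and}\quad
  \mathring M\coloneqq M\setminus(P\times\R/\Z).
\end{equation*}
Write $w = e^{-(s+i\theta)}$.
The \textbf{ends} of $\mathring\Sigma$ and $\mathring M$ are the regions $\{s>0\}$, and the \textbf{core} is their complement.
$Y$ is obtained by truncating each end of $\mathring M$ and attaching $(\R/2\pi\Z)\times D^2$ so that the $\tau$--circles bound the discs.
In particular, $\mathring M$ inherits a spin structure.

\emph{Choose} metrics $(g_\tau)_{\tau\in\R}$ on $\mathring\Sigma$ which equal $\rd s^2+\rd\theta^2$ on the ends and descend to a smooth fibrewise metric on $\mathring M$.
They make each fibre $\Sigma_\tau$ of $M$ into a Riemann surface on which the coordinates $w$ are holomorphic.

\begin{definition}
  A connection $B$ on $E\to\mathring M$ is \textbf{admissible} if on the ends
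  \begin{equation}
    \label{Eq_Ends}
    B = \rd + \tfrac14\diag(i,-i)\,\rd\theta.
  \end{equation}
  In this case $e_1\coloneqq(e^{s/4},0)$ and $e_2\coloneqq(0,e^{-s/4})$ form a holomorphic frame on the ends of each page $\mathring\Sigma_\tau$.
  Use this frame to extend $E$ to a bundle $\bar E$ over $M$.
  The restriction $\bar E_\tau$ to $\Sigma_\tau$ is a holomorphic bundle with trivial determinant.
  It is \textbf{very stable} if for every holomorphic line subbundle $N\subset\bar E_\tau$
  \begin{equation*}
    H^0\bigl(\Sigma_\tau,K\otimes N^2\otimes\sO(I_N)\bigr) = 0
    \quad\text{with}\quad
    I_N\coloneqq\{p\in P : N_p = \C e_2\}.
  \end{equation*}
  Here $K$ denotes the canonical bundle of $\Sigma_\tau$.
\end{definition}

\subsection{Very stable pages}

\begin{prop}
  \label{Prop_VeryStable}
  There is an admissible connection such that $\bar E_\tau$ is very stable for every $\tau$.
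\end{prop}

\begin{proof}
  Let $B_0$ be admissible.
  Choose a separable Banach space $\mathscr{V}$ of smooth $\mathfrak{su}(2)$--valued $1$--forms supported in the core, continuously embedded in $C^\infty$, whose $C^0$ closure contains all such forms with support in the interior of the core.
  For example, take the $\ell^1$ span of a suitably rescaled dense sequence.

  Let $I\subset P$.
  Consider the separable Banach manifold of pairs $(\tau,N)$, where $N$ is a $W^{1,4}$ section of $\bP(\bar E)$ over $\Sigma_\tau$ with $N_p = \C e_2$ for every $p\in I$.
  For $b\in\mathscr{V}$ consider the equation
  \begin{equation}
    \label{Eq_Holomorphic}
    \delbar_{B_0+b}N = 0.
  \end{equation}
  Its solutions are holomorphic line subbundles.
  At a solution, the derivative with respect to $N$ is the Dolbeault operator of $\Hom(N,\bar E_\tau/N) = N^{-2}$, restricted to the sections vanishing on $I$.
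  This is a complex linear Fredholm operator.
  By Serre duality, the annihilator of its image is
  \begin{equation*}
    C \coloneqq H^0\bigl(\Sigma_\tau,K\otimes N^2\otimes\sO(I)\bigr).
  \end{equation*}
  The derivative with respect to $b$ in the direction $\dot b$ is the component of $(\dot b|_{\Sigma_\tau})^{0,1}$ in $\Hom(N,\bar E_\tau/N)$.
  Taking the $(0,1)$ part identifies $T^*\Sigma\otimes\mathfrak{su}(2)$ with $\Lambda^{0,1}T^*\Sigma\otimes\mathfrak{sl}_2(\C)$.
  Hence an element of $C$ which annihilates all of these variations vanishes on the core, and thus identically.
  Therefore, \eqref{Eq_Holomorphic} is cut out transversely as an equation for $(b,\tau,N)$.

  By the Sard--Smale theorem, there is a $b\in\mathscr{V}$ such that, for every $I$, \eqref{Eq_Holomorphic} is cut out transversely as an equation for $(\tau,N)$.
  Since $\tau$ is a single real parameter, $\dim_\R C\leq1$ at every solution.
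  Since $C$ is a complex vector space, $C = 0$.
  The assertion follows by taking $I = I_N$.
\end{proof}

\emph{Fix} a connection $B$ as in Proposition~\ref{Prop_VeryStable}.
Denote by $D_\tau$ the Dirac operator of $(\mathring\Sigma_\tau,g_\tau)$ twisted by $B$.

\begin{prop}
  \label{Prop_Page}
  There is a $c_0>0$ such that $\Abs{\phi}_{H^1}\leq c_0\Abs{D_\tau\phi}_{L^2}$ for every $\tau$ and every test spinor $\phi$ on $\mathring\Sigma_\tau$.
\end{prop}

\begin{proof}
  The curvature term in the Weitzenb\"ock formula is supported in the core.
  The holonomy of $S\otimes E$ along the $\theta$--circles in the ends squares to $-1$.
  Therefore, by Lemma~\ref{Lem_Circle}, uniformly in $\tau$,
  \begin{equation}
    \label{Eq_Core}
    \Abs{\phi}_{H^1}^2 \lesssim \Abs{D_\tau\phi}_{L^2}^2 + \Abs{\phi}_{L^2(\mathrm{core})}^2.
  \end{equation}
  $D_\tau$ exchanges the summands of $S\otimes E = (K^{1/2}\otimes E)\oplus(K^{-1/2}\otimes E)$.
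  So does the tensor product of the quaternionic structures of $S$ and $E$, which is parallel and commutes with $D_\tau$.
  Hence it is enough to consider test sections of $K^{1/2}\otimes E$.
  On these $D_\tau$ is a constant multiple of $\delbar_B$.

  Suppose that the assertion fails.
  Then there are $\tau_k\to\tau$ and such test sections $\phi_k$ on $\mathring\Sigma_{\tau_k}$ with $\Abs{\phi_k}_{H^1} = 1$ and $\Abs{\delbar_B\phi_k}_{L^2}\to0$.
  Squaring removes the Euclidean line bundle: $q_k\coloneqq\phi_k\otimes\phi_k$, extended by zero, is a smooth section of $K\otimes\mathrm{Sym}^2E$ over all of $\mathring\Sigma_{\tau_k}$.
  It has rank at most one everywhere.
  By the Cauchy--Schwarz inequality,
  \begin{equation*}
    \Abs{q_k}_{W^{1,1}}\lesssim1 \quad\text{and}\quad \Abs{\delbar_Bq_k}_{L^1}\to0.
  \end{equation*}
  By \eqref{Eq_Core}, the $L^1$ norm of $q_k$ over the core is bounded away from zero for $k\gg1$.
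  Identify the nearby pages and the bundles over them.
  By Rellich's theorem, a subsequence of $q_k$ converges in $L^1_{\mathrm{loc}}$ and almost everywhere.
  The limit $q$ is a non-zero, integrable, holomorphic section over $\mathring\Sigma_\tau$ of rank at most one.

  On each end write
  \begin{equation*}
    q = (q_{11}e_1^2 + 2q_{12}e_1e_2 + q_{22}e_2^2)\,\frac{\rd w}{w}.
  \end{equation*}
  The functions $q_{ij}$ are holomorphic on the punctured disc, and
  \begin{equation*}
    \int \bigl(e^{s/2}\abs{q_{11}} + \abs{q_{12}} + e^{-s/2}\abs{q_{22}}\bigr)\,\rd s\,\rd\theta < \infty.
  \end{equation*}
  Inspection of the Laurent coefficients shows that the $q_{ij}$ extend over $w = 0$ and that $q_{11}(0) = q_{12}(0) = 0$.
  Thus $q$ is a meromorphic section of $K\otimes\mathrm{Sym}^2\bar E_\tau$ with at most simple poles along $P$ and residues in $\C e_2^2$.
  Being generically of rank one, it takes values in $K\otimes N^2$ for a holomorphic line subbundle $N\subset\bar E_\tau$.
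  If $q$ has a pole at $p$, then $N_p = \C e_2$.
  Therefore, $q$ is a non-zero element of $H^0(K\otimes N^2\otimes\sO(I_N))$.
  This is impossible because $\bar E_\tau$ is very stable.
\end{proof}

\subsection{Stretching and closing up}

\begin{proof}[Proof of Theorem~\ref{Thm_Three}]
  For $\rho\geq1$ equip $\mathring M$ with the metric $\rho^2\rd\tau^2+g_\tau$.
  The following quantities are $O(\rho^{-1})$, uniformly on $\mathring M$: the second fundamental form of the pages, the difference between the scalar curvatures of $\mathring M$ and of the pages, and the contraction of $F_B$ with the unit normal $\rho^{-1}\partial_\tau$.
  The restriction of $S$ to a page is a spinor bundle of that page, and the two spin connections differ by a term linear in the second fundamental form.
  Compare the Weitzenb\"ock formulae for $D$ and $D_\tau$, and discard the square of the normal derivative.
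  This shows that every test spinor on $\mathring M$ satisfies
  \begin{equation*}
    \Abs{D\phi}_{L^2}^2
    \geq
    \int_0^1 \Bigl(\Abs{D_\tau\phi}_{L^2(\mathring\Sigma_\tau)}^2 - c_1\rho^{-1}\Abs{\phi}_{H^1(\mathring\Sigma_\tau)}^2\Bigr)\,\rho\,\rd\tau
  \end{equation*}
  with $c_1$ independent of $\rho$.
  By Proposition~\ref{Prop_Page}, $\rho$ can be fixed so that
  \begin{equation}
    \label{Eq_Torus}
    \Abs{\phi}_{L^2} \leq 2c_0\Abs{D\phi}_{L^2}.
  \end{equation}

  Choose a metric of non-negative curvature on $D^2$ which near the boundary is a flat cylinder of circumference $\rho$.
  Let $\ell\geq1$.
  Truncate the ends of $\mathring M$ at $s = \ell$ and attach copies of $(\R/2\pi\Z)\times D^2$, with the product metric and the connection \eqref{Eq_Ends}.
  This yields a smooth metric on $Y$ and a smooth connection on $E\to Y$.
  Denote by $Y_0$ the union of the core and $\{0<s<\ell\}$, and by $Y_1$ the complement of the core.

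  Test spinors supported in $Y_0$ satisfy \eqref{Eq_Torus}.
  Each component of $Y_1$ is the product of the $\theta$--circle and a surface of non-negative curvature, and $B$ is flat on it.
  By Lemma~\ref{Lem_Circle} and the Weitzenb\"ock formula, test spinors supported in $Y_1$ satisfy
  \begin{equation*}
    \Abs{\phi}_{L^2} \leq 4\Abs{\nabla\phi}_{L^2} \leq 4\Abs{D\phi}_{L^2}.
  \end{equation*}
  Choose functions $\beta_0$ and $\beta_1$, supported in $Y_0$ and $Y_1$ respectively, with $\beta_0^2+\beta_1^2 = 1$ and $\abs{\rd\beta_i}\lesssim\ell^{-1}$.
  For every test spinor on $Y$
  \begin{equation*}
    \Abs{\phi}_{L^2}^2
    = \sum_{i=0}^1\Abs{\beta_i\phi}_{L^2}^2
    \lesssim \sum_{i=0}^1\Abs{D(\beta_i\phi)}_{L^2}^2
    \lesssim \Abs{D\phi}_{L^2}^2 + \ell^{-2}\Abs{\phi}_{L^2}^2
  \end{equation*}
  with constants independent of $\ell$.
  Fix $\ell$ so large that the last term can be absorbed.
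  A further application of the Weitzenb\"ock formula gives $\Abs{\phi}_{H^1}\leq c\Abs{D\phi}_{L^2}$ for all test spinors, and thus, by density, on every $H_0^1\Gamma(Y\setminus Z,S\otimes E\otimes\fl)$.

  After identifying the spinor bundles, a $C^1$--small change of the metric and the connection changes $D$ by a first order operator with uniformly small coefficients, which do not involve $Z$ or $\fl$.
  Therefore, the estimate persists on a $C^1$ neighbourhood.
  Finally, by Lemma~\ref{Lem_CutOff}, a $\Z/2\Z$ harmonic spinor with values in $S\otimes E$ would be a non-zero element of $\ker D$ in some $H_0^1\Gamma(Y\setminus Z,S\otimes E\otimes\fl)$.
\end{proof}

\end{document}
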